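\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathfrak d}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tv}{{\mathrm{TV}}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{Var}

\begin{document}
\title{Cutoff for the random-cluster model away from criticality}
\author{Claude}
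\date{Autonomous unpublished manuscript}

\begin{abstract}
Glauber dynamics for the random-cluster model resamples one edge at a time, with a probability that depends on connections of arbitrary length. On $(\Z/n\Z)^d$ it is known to mix in time $O(\log n)$ whenever there is weak spatial mixing, on either side of the critical point. Cutoff, however, had been proved only in a perturbative range of the edge parameter $p$.

We prove cutoff at every non-critical $p$ with weak spatial mixing, for all $d\geq2$ and all real $q>1$. This covers every $p\neq p_c$ in two dimensions, every $p<p_c$ in any dimension, and every $p\neq p_c$ in any dimension in the Ising case $q=2$. The mixing time is asymptotic to $(d/2\lambda_\infty)\log n$, where $\lambda_\infty$ is the infinite-volume spectral gap, and the cutoff window is $O(1)$.

The proof is built on the sparse update supports of Lubetzky and Sly. It requires neither a finite range of interaction, nor strong spatial mixing, nor a logarithmic Sobolev inequality.
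\end{abstract}

\maketitle

\section{Introduction}

A sequence of Markov chains has \emph{cutoff} if its total-variation distance from equilibrium stays close to $1$ up to some time, and then falls close to $0$ within a much shorter time. Lubetzky and Sly \cite{LS13} proved that this happens for Glauber dynamics of the high-temperature Ising model on the torus. Their argument relies on the fact that an update inspects only a bounded neighborhood. This paper treats the random-cluster model, where a single update may depend on the entire configuration.

The random-cluster model, with edge parameter $p$ and cluster weight $q$, is the common graphical representation of percolation and of the Ising and Potts models. Its Glauber dynamics does not see the bottleneck between the ordered phases of the spins, and so it can be fast at low temperature as well as at high temperature. The order of its mixing time is by now known in large parts of the phase diagram (see Section~\ref{sec:background}). Much less was known about cutoff. Ganguly and Seo \cite{GaSe} proved it for sufficiently small $p$, with a window of $O(\log\log n)$. To our knowledge the question has remained open outside the perturbative regime, even for $q=2$ in two dimensions.

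Our first result answers it at all non-critical parameters of the planar model.

\begin{maintheorem}\label{thm:Z2}
Let $q>1$, let $p_c=\sqrt q/(1+\sqrt q)$, and let $p\in(0,1)\setminus\{p_c\}$. The continuous-time Glauber dynamics for the random-cluster model on $(\Z/n\Z)^2$ has cutoff at $\lambda_\infty^{-1}\log n$ with a window of $O(1)$, where $\lambda_\infty$ is the spectral gap in infinite volume.
\end{maintheorem}

Here $\tmix(\epsilon)$ is the first time at which the distance from equilibrium is at most $\epsilon$ for every initial state. Cutoff at $a_n$ means that $\tmix(\epsilon)/a_n\to1$ for each $0<\epsilon<1$. A window of $O(1)$ means that $\tmix(\epsilon)-\tmix(1-\epsilon)$ stays bounded for each such $\epsilon$.

In general dimension we assume \emph{weak spatial mixing}: the effect of the boundary condition of a box on its central edge decays exponentially in the side-length (Definition~\ref{def:wsm}). Write $p_c=p_c(q,d)$ for the critical point.

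\begin{maintheorem}\label{thm:Zd}
Let $d\geq2$, $q>1$ and $p\in(0,1)\setminus\{p_c\}$, and suppose that weak spatial mixing holds. Then $\lambda_\infty>0$, and there is a constant $C$ such that the Glauber dynamics on $(\Z/n\Z)^d$ satisfies
\[
\Big|\tmix(\epsilon)-\frac{d}{2\lambda_\infty}\log n\Big|\leq C\log\log n\,,\qquad
\tmix(\epsilon)-\tmix(1-\epsilon)\leq C\log(1/\epsilon)
\]
for every fixed $0<\epsilon<\frac12$ and all large $n$.
\end{maintheorem}

Weak spatial mixing is known throughout the subcritical phase \cite{DRT}, and for $q=2$ also throughout the supercritical phase \cite{DGR}.

\begin{maincoro}\label{cor:regimes}
In every dimension $d\geq2$, the conclusion of Theorem~\ref{thm:Zd} holds for all $q>1$ and $p<p_c$. When $q=2$ it holds for all $p\neq p_c$.
\end{maincoro}

The cutoff is first located in terms of the spectral gap of a torus of poly-logarithmic size. The passage to $\lambda_\infty$ uses the following estimate.

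\begin{maintheorem}\label{thm:gap}
Under the assumptions of Theorem~\ref{thm:Zd}, the spectral gap $\lambda(n)$ on $(\Z/n\Z)^d$ satisfies $|\lambda(n)-\lambda_\infty|\leq n^{-\alpha}$ for all large $n$, where $\alpha=\frac1{10(d+3)}$.
\end{maintheorem}

Note that the window in Theorem~\ref{thm:Zd} is bounded, whereas its position is determined only up to $O(\log\log n)$. We make no claim at $p=p_c$. For $d\geq3$, $q\neq2$ and $p>p_c$, weak spatial mixing remains a hypothesis.

\subsection{Background and previous work}\label{sec:background}
Let $E_n$ be the edge set of $\T_n=(\Z/n\Z)^d$. A configuration $\omega\in\{0,1\}^{E_n}$ declares each edge open ($1$) or closed ($0$). The \emph{random-cluster measure} is
\[
\pi_n(\omega)\propto p^{|\omega|}(1-p)^{|E_n|-|\omega|}q^{k(\omega)}\,,
\]
where $|\omega|$ counts the open edges and $k(\omega)$ counts the connected components of the open subgraph. We refer to \cite{Grimmett} for its basic properties. In the \emph{Glauber dynamics} $(X_t)$, each edge $e$ is updated at rate $1$, and is then declared open with probability
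\begin{equation}\label{eq:rule}
\kappa_e(\omega)=\begin{cases}p&\text{if the endpoints of $e$ are connected in $\omega\setminus\{e\}$},\\[2pt]
\hat p=\frac{p}{p+q(1-p)}&\text{otherwise}.\end{cases}
\end{equation}
For $q=1$ this is a product chain, for which cutoff is classical.

Blanca and Sinclair \cite{BS} proved that the mixing time has order $\log n$ on planar boxes for all $p\neq p_c$. On tori of any dimension, weak spatial mixing implies mixing in time $O(\log n)$; see Gheissari and Sinclair \cite{GhSi} and the related work of Harel and Spinka \cite{HS}. Both build on an argument of Martinelli and Olivieri \cite{MO} for attractive spin systems. The behavior at $p_c$ can be entirely different: for $d=2$ and $q>4$ mixing on the torus is exponentially slow \cite{GL}.

For the Ising model, the window $O(\log\log n)$ of \cite{LS13} was reduced to $O(1)$ by information percolation \cite{LS16}. That method has since given cutoff at sufficiently high temperature for the Swendsen--Wang dynamics \cite{NS} and for Potts Glauber dynamics \cite{SY}. It is also the basis of \cite{GaSe}, the result closest to ours. There, $p$ is taken small enough that connections can be controlled by subcritical Bernoulli percolation. No such comparison is available for all $p<p_c$, nor above $p_c$. A different route to cutoff is the criterion of Pedrotti and Salez \cite{PS}. It requires a Poincar\'e inequality for the law of the chain at finite times, which we do not know for \eqref{eq:rule}.

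\subsection{Uniform mixing and perfect sampling}
The next theorem takes the place of the log-Sobolev inequality in our proof. It shows in particular that the $L^\infty$ mixing time is $O(\log n)$. Let $P_t$ denote the heat kernel.

\begin{maintheorem}\label{thm:uniform}
Under the assumptions of Theorem~\ref{thm:Zd} there is a constant $C_1$ such that, for all large $n$ and all $t\geq C_1\log n$,
\[
\max_{x,y}\Big|\frac{P_t(x,y)}{\pi_n(y)}-1\Big|\leq n^{C_1}\ee^{-\lambda(n)t}\,.
\]
\end{maintheorem}

Let $T_n$ be the time at which the chains started from the all-open and all-closed states meet under the monotone coupling. It has the law of the coalescence time in coupling from the past \cite{PW}, and was studied for this model in \cite{CEGW}. We find that it is concentrated at twice the mixing time.

\begin{maintheorem}\label{thm:cftp}
Under the assumptions of Theorem~\ref{thm:Zd} there is a constant $C$ such that $|T_n-(d/\lambda_\infty)\log n|\leq C\log\log n$ with probability tending to $1$.
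\end{maintheorem}

\subsection{Main techniques}
The central idea is that of \cite{LS13}. Condition on the updates in a final time interval of length $O(\log\log n)$. The output then depends on the earlier configuration only through a sparse set, the \emph{update support}. The pieces of this set evolve almost independently, each like a chain on a small torus, and for the resulting product chain $L^2$ estimates are sharp. Our barrier dynamics, and our lower bound by planting many copies of a slow configuration, are also adapted from \cite{LS13}. Three further ingredients are needed.

First, \cite{LS13} controls the small tori by a log-Sobolev inequality, derived from strong spatial mixing. We use only the monotone coupling. A multiscale estimate on its disagreement set bounds the density of the chain in $L^\theta$ for some $\theta>1$, and the standard iteration for semigroups (cf.\ \cite{SC}) improves this to $L^\infty$. The principle that a coupling with few disagreements controls a divergence appears in other forms in \cite{MP,PoWu}.

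Second, the dynamics has no finite speed of propagation from an arbitrary state. As in \cite{BS,GaSe} we use a burn-in period. A coarse-graining in the manner of Pisztora \cite{Pisztora} shows that after a \emph{constant} time, on either side of $p_c$, updates are decided locally up to exponential tails.

Third, the projection onto the support loses poly-logarithmic factors, and these account for the window in \cite{LS13,GaSe}. We undo the projection by reversing time in the final interval. The density of the chain itself is then seen to be nearly a product of almost independent factors close to $1$. For such a product, as in Kakutani's theorem, the $L^2$ norm is bounded as soon as the total-variation distance is bounded away from $1$. The spectral gap then completes the mixing in constant time.

\section{Preliminaries}

From now on $d,p,q$ are as in Theorem~\ref{thm:Zd}, all tori are large, and $C,c$ are positive constants depending only on $d,p,q$. We write $\pi=\pi_n$ when the torus is clear, $\pi_A$ for the marginal on a set of edges $A$, and $\pi[f]$ for expectation. The total-variation distance between two finite measures is half their $\ell^1$ distance. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$, uniformly in all other data.

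The \emph{base} of the edge from $y$ to $y+\mathbf e_i$ is $y$, and the distance between two edges is the $\ell^\infty$ distance between their bases. The \emph{box} $B(e,R)$ consists of the edges within distance $R$ of $e$. Its boundary is the set of its vertices that touch an edge outside it. Boxes of radius at most $n/4$ in $\T_n$ are identified with boxes of $\Z^d$.

\subsection{The monotone coupling}
Let $\phi_B^0$ and $\phi_B^1$ be the free and wired random-cluster measures on a box $B$. Their Glauber dynamics use the following \emph{thresholds} in place of $\kappa_e$. We have $\kappa_e^{B,0}=p$ if the endpoints of $e$ are joined by an open path in $B\setminus\{e\}$. We have $\kappa_e^{B,1}=p$ if they are so joined, or if both are joined in $B\setminus\{e\}$ to the boundary. In all other cases the value is $\hat p$. These functions are increasing, and for $e\in B'\subset B$,
\begin{equation}\label{eq:sandwich}
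\kappa_e^{B',0}\leq\kappa_e^{B,0}\leq\kappa_e\leq\kappa_e^{B,1}\leq\kappa_e^{B',1}\,.
\end{equation}
Given any states of edges outside $B$, the law of $\omega(B)$ lies stochastically between $\phi_B^0$ and $\phi_B^1$. Given all the other edges, each state of an edge has probability at least $a=\min(\hat p,1-p)$.

An \emph{update sequence} $W$ consists of a rate-one Poisson process for each edge, with an independent uniform mark $U\in[0,1]$ at each point. An update opens its edge if $U$ is at most the threshold, and closes it otherwise. Chains driven by the same $W$ remain ordered if their initial states and their thresholds are ordered.

\subsection{Mixing and the spectral gap}
Put $\dd_n(t)=\max_x\|P_t(x,\cdot)-\pi_n\|_\tv$. The spectral gap is
\[
\lambda(n)=\inf_f\frac{\cE(f)}{\var(f)}\,,\qquad \cE(f)=\sum_e\pi_n\big[\kappa_e(1-\kappa_e)(\nabla_ef)^2\big]\,,
\]
where $f$ is non-constant and $\nabla_ef$ is the difference between its values with $e$ open and with $e$ closed. We define $\lambda_\infty=\lambda(\infty)$ by the same formula, using the wired measure $\pi_\infty$ on $\Z^d$ and functions of finitely many edges. Taking $f=\omega(e)$ gives $\lambda(n)\leq1$.

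Testing on an eigenfunction gives $\ee^{-\lambda(n)t}\leq\max_{x,y}\|P_t(x,\cdot)-P_t(y,\cdot)\|_\tv$, and this is at most $\P(T_n>t)$. So for each $t$ there is an edge $e$ with
\begin{equation}\label{eq:slow-edge}
\P_{\mathbf 1}(X_t(e)=1)-\P_{\mathbf 0}(X_t(e)=1)\geq\frac{\ee^{-\lambda(n)t}}{dn^d}\,,
\end{equation}
where $\mathbf 1$ and $\mathbf 0$ are the all-open and all-closed states.

\subsection{Weak spatial mixing}\label{sec:wsm}

\begin{definition}\label{def:wsm}
Let $w(R)=\phi^1_{B(e,R)}(\omega(e)=1)-\phi^0_{B(e,R)}(\omega(e)=1)$. \emph{Weak spatial mixing} holds if $w(R)\leq C\ee^{-\gamma R}$ for some $C,\gamma>0$ and all $R$.
\end{definition}

We use the following known results.
\begin{enumerate}[(i)]
\item If $q\geq1$ and $p<p_c$, then in the wired cube of radius $R$ the center is connected to the boundary with probability at most $\ee^{-cR}$ \cite{DRT}. Exploring the cluster of the boundary shows, as usual, that $w(R)$ is at most the wired probability that it touches $e$. Hence weak spatial mixing holds.
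\item If $d=2$ and $q\geq1$, then $p_c$ is the self-dual point $\sqrt q/(1+\sqrt q)$ \cite{BD}. Duality exchanges the free and wired measures, so (i) also gives weak spatial mixing for $p>p_c$.
\item If $q=2$, $d\geq3$ and $p>p_c$, then weak spatial mixing holds \cite{DGR}.
\end{enumerate}
Thus Theorem~\ref{thm:Z2} and Corollary~\ref{cor:regimes} follow from Theorem~\ref{thm:Zd}.

For $B=B(e,R)$ define the \emph{two-arm event} $J_e^R=\{\kappa_e^{B,0}\neq\kappa_e^{B,1}\}$. It says that in $B\setminus\{e\}$ both endpoints of $e$ are joined to the boundary, but not to each other. Outside this event, $\kappa_e$ is determined by $\omega(B)$.

\begin{lemma}\label{lem:static}
\begin{enumerate}[(a)]
\item Let $A\subset E_n$ and $R\leq n/4$. Given the states of any edges at distance greater than $R$ from $A$, the law of $\omega(A)$ is within total-variation distance $2|A|w(R)$ of $\pi_A$.
\item For $8R\leq n,n'\leq\infty$, the marginals of $\pi_n$ and $\pi_{n'}$ on $B(e,R)$ are within distance $2|B(e,R)|w(R)$ of each other.
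\item For $4R\leq n\leq\infty$ we have $\pi_n(J_e^R)\leq w(R)/(p-\hat p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\nu$ and $\nu'$ lie stochastically between $\nu^-$ and $\nu^+$. Coupling each of them monotonically with one sample of $\nu^+$ gives
\[
\|\nu_A-\nu'_A\|_\tv\leq2\sum_{f\in A}\big(\nu^+[\omega(f)]-\nu^-[\omega(f)]\big)\,.
\]
For (a), let $\nu^\pm$ be $\pi$ conditioned on all the distant edges being open, respectively closed. For (b), let $\nu^\pm$ be the wired and free measures on $B(e,2R)$. In both cases each summand is at most $w(R)$. For (c), with $B=B(e,R)$,
\[
(p-\hat p)\,\pi_n(J_e^R)=\pi_n[\kappa_e^{B,1}-\kappa_e^{B,0}]\leq\phi_B^1[\kappa_e^{B,1}]-\phi_B^0[\kappa_e^{B,0}]=w(R)\,.\qedhere
\]
\end{proof}

Since part (a) is uniform in the conditioning, near-independence survives the multiplication of $\pi$ by many local factors.

\begin{lemma}\label{lem:tilt}
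Let $A_1,\ldots,A_k\subset E_n$ be nonempty sets at mutual distances greater than $\log^2n$, and let $h_i$ be a function of $\omega(A_i)$ with values in $[\frac14,4]$. Then $\pi[\prod h_i]/\prod\pi[h_i]-1$ is negligible. If $\pi[h_i]=1$ for all $i$, then the marginal of $(\prod h_i)\pi$ on $\bigcup A_i$ is at negligible distance from $\bigotimes h_i\pi_{A_i}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:static}(a), conditioning on the other sets changes the mean of $h_i$ by a negligible relative amount. As $k\leq dn^d$, the first claim follows by integrating out the factors one at a time.

Now normalize $(\prod h_i)\pi$ to a probability measure. The conditional law of $\omega(A_i)$ given the other sets is proportional to $h_i$ times the corresponding conditional law under $\pi$. It is therefore at negligible distance from $h_i\pi_{A_i}$. By averaging, the same holds given only $A_1,\ldots,A_{i-1}$, and we couple the sets one after another.
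\end{proof}

Next we pass from spatial to temporal mixing. Let $B=B(e,L)$ and $t\geq L$. During $[t-L,t]$, run the wired chain on $B$ from $\mathbf 1$ and the free chain on $B$ from $\mathbf 0$. Call $e$ \emph{$L$-settled at time $t$} if the two chains agree at $e$ at time $t$. This event depends only on the updates in $B\times[t-L,t]$. When it occurs, every chain whose thresholds on $B$ lie between the free and the wired ones takes the same value at $(e,t)$. Let $\psi(L)$ be the probability that $e$ is not $L$-settled.

The following estimate is due to Martinelli and Olivieri \cite{MO} for spin systems; for the random-cluster model see \cite{HS,GhSi}. We include the short proof.

\begin{lemma}\label{lem:settle}
We have $\psi(L)\leq C\ee^{-cL}$, and consequently $\lambda(n)\geq c$.
\end{lemma}

\begin{proof}
By \eqref{eq:sandwich}, $\psi$ is non-increasing and $\lim_L\psi(L)\leq w(k)$ for every $k$, so $\psi(L)\to0$. We claim that for $k\leq L$,
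\begin{equation}\label{eq:recursion}
\psi(2L)\leq|B(e,k)|\,\psi(L)^2+w(k)\,.
\end{equation}
Let $Z^+$ and $Z^-$ be the two chains on $B(e,2L)$ during $[0,2L]$, and let $B=B(e,k)$. At time $L$ they differ somewhere on $B$ with probability at most $|B|\psi(L)$. For them to differ at $(e,2L)$, the edge $e$ must fail to be $L$-settled at time $2L$, which is independent of the updates before time $L$. This gives the first term.

Suppose instead that they agree on $B$ at time $L$. Then both agree there with a stationary chain $Y$ on a large torus. From then on they lie between the free and wired chains $V^-\leq V^+$ on $B$ started from $Y_L(B)$. The law of $Y_L(B)$ lies between $\phi^0_B$ and $\phi^1_B$, so $\E[V^+_{2L}(e)-V^-_{2L}(e)]\leq w(k)$. This proves \eqref{eq:recursion}.

If $\psi(L)\leq\ee^{-b}$ with $b$ large and $b\leq\gamma L/4$, then the choice $k=\lceil2b/\gamma\rceil$ yields $\psi(2L)\leq Cb^d\ee^{-2b}$. Define $b_{j+1}=2b_j-\log(Cb_j^d)$. If $b_0$ is large then $b_0/2\leq2^{-j}b_j\leq b_0$ for all $j$. Choosing $L_0\geq4b_0/\gamma$ with $\psi(L_0)\leq\ee^{-b_0}$, we obtain $\psi(2^jL_0)\leq\ee^{-b_j}$ for all $j$, which proves the first claim. For the second, \eqref{eq:slow-edge} gives $\ee^{-\lambda(n)L}\leq dn^d\psi(L)$ with $L=\lfloor n/4\rfloor$.
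\end{proof}

\section{Reducing $L^1$ mixing to mixing on small tori}\label{sec:reduction}

In this section we bound the distance from equilibrium on $\T_n$, in both directions, by the spectral gap of the torus of side-length
\[
r=\big\lceil(\log n)^{10(d+3)}\big\rceil\,.
\]

\begin{theorem}\label{thm:reduction}
There is a constant $C_2$ such that the following holds for every $t=t(n)$ of order $\log n$.
\begin{enumerate}[1.]
\item If $n^dr^{C_2}\ee^{-2\lambda(r)t}\to0$, then $\dd_n(t)\to0$.
\item If $n^dr^{-3d}\ee^{-2\lambda(r)t}\to\infty$, then $\dd_n(t)\to1$.
\end{enumerate}
\end{theorem}

We begin with the two ingredients that replace the log-Sobolev inequality and the finite range of interaction. Parts~1 and~2 are then proved in Sections~\ref{sec:upper} and~\ref{sec:lower}.

\subsection{From coupling to uniform mixing}

\begin{lemma}\label{lem:Ltheta}
There are $\theta\in(1,2]$, independent of $n$, and $t_0=O(\log n)$ such that $\|P_{t_0}(x,\cdot)/\pi\|_{L^\theta(\pi)}\leq2$ for all $x$.
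\end{lemma}

\begin{proof}
Let $j_0\geq3$ and $K$ be large constants, and let $t_0=2^J\in[K\log n,2K\log n)$. For $j_0\leq j\leq J$, cut $\{0,\ldots,n-1\}^d$ along the dyadic grid of mesh $2^j$. A \emph{$j$-cell} is the set of edges based in one of the parts.

Couple the chain $X$ started at $x$ with a stationary chain $Y$. For a family $\cA$ of $j_0$-cells, let $H_\cA$ be the event that $\cA$ is exactly the family of $j_0$-cells on which $X_{t_0}\neq Y_{t_0}$. Let $k_j(\cA)$ be the number of $j$-cells containing a member of $\cA$.

On $H_\cA$, each of these $k_j(\cA)$ cells contains an edge that is not $2^j$-settled at time $t_0$. For a single cell this has probability at most $\exp(-c2^j)$, by Lemma~\ref{lem:settle} and since $j_0$ is large. A greedy choice finds $9^{-d}k_j(\cA)$ of the cells at mutual distances greater than $2^{j+1}$, and for these the events are independent. Hence $\P(H_\cA)\leq\exp(-c_12^jk_j(\cA))$ for every $j$, with $c_1>0$ independent of $j_0$. Average the exponents with weights $\beta_j=j^{-2}$ for $j<J$ and $\beta_J=\frac12$, whose sum is at most $1$:
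\begin{equation}\label{eq:multiscale}
\P(H_\cA)\leq\exp\Big(-c_1\sum_{j=j_0}^J\beta_j2^jk_j(\cA)\Big)\,.
\end{equation}

Write $P_{t_0}(x,\cdot)/\pi=\sum_\cA f_\cA$, where $f_\cA(y)=\P(X_{t_0}=y,\,H_\cA)/\pi(y)$. Then $\|f_\cA\|_1=\P(H_\cA)$. On the event in the numerator, $Y_{t_0}$ agrees with $y$ outside the cells of $\cA$. Therefore $\|f_\cA\|_\infty\leq a^{-m|\cA|}$, where $m=d2^{j_0d}$. Choose $\theta\in(1,2]$ with $a^{-m(1-1/\theta)}\leq\ee$. Since $|\cA|=k_{j_0}(\cA)$, \eqref{eq:multiscale} gives
\[
\|f_\cA\|_\theta\leq\|f_\cA\|_\infty^{1-1/\theta}\|f_\cA\|_1^{1/\theta}\leq\ee^{|\cA|}\,\P(H_\cA)^{1/2}\leq\exp\Big(-\sum_jb_jk_j(\cA)\Big)\,,
\]
where $b_j=\frac12c_1\beta_j2^j-1$. We take $j_0$ so large that $b_j\geq2^d$ for all $j$.

It remains to sum over $\cA$. For a given $j$-cell, sum $\exp(-\sum_{i\leq j}b_ik_i(\cA))$ over the nonempty families $\cA$ inside it, and let $S_j$ be the maximum of this sum over the $j$-cells. Then $S_{j_0}\leq1$, and inductively
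\[
S_j\leq\ee^{-b_j}(1+S_{j-1})^{2^d}\leq2^{2^d}\ee^{-b_j}\leq1\,.
\]
Thus $\sum_\cA\|f_\cA\|_\theta\leq(1+S_J)^{n^d}\leq\exp(2^{2^d}n^d\ee^{-b_J})$, which is at most $2$ if $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
By reversibility, Lemma~\ref{lem:Ltheta} says that $\|P_{t_0}\|_{1\to\theta}\leq2$. For $u\geq1$ and $f\geq0$, Jensen's inequality gives $(P_{t_0}f)^u\leq P_{t_0}(f^u)$, and so $\|P_{t_0}\|_{u\to\theta u}\leq2^{1/u}$. Apply this with $u=1,\theta,\theta^2,\ldots$ until the exponent exceeds $2$. We obtain a time $t_1=O(\log n)$ with
\begin{equation}\label{eq:smoothing}
\|P_{t_1}\|_{2\to\infty}=\|P_{t_1}\|_{1\to2}\leq C\,.
\end{equation}
Hence $\|P_t-\pi\|_{1\to\infty}\leq C^2\ee^{-\lambda(n)(t-2t_1)}$ for $t\geq2t_1$. Since $\lambda(n)\leq1$, the theorem follows.
\end{proof}

\subsection{Eliminating long connections}
At equilibrium, two-arm events are rare by Lemma~\ref{lem:static}(c). We show that they are already rare after a constant time. This is the only place where we use that $p\neq p_c$.

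\begin{lemma}\label{lem:burn}
There is a constant $u_0$ such that $\P_x(X_u\in J_e^R)\leq C\ee^{-cR}$ for all $x$ and $e$, all $u\geq u_0$ and all $R\leq n/4$.
\end{lemma}

\begin{proof}
Let $\Lambda(y,R)$ be the subgraph spanned by $y+[-R,R]^d$. We first fix a constant $K\geq3$ and define, for each $k$, an event $G$ depending on $\Lambda(0,(K+1)k)$, such that $\pi_\infty(G)\to1$ as $k\to\infty$.

If $p<p_c$, let $K=3$, and let $G$ be the event that no open path joins $\Lambda(0,k)$ to $\partial\Lambda(0,Kk)$. Its probability tends to $1$ by (i) in Section~\ref{sec:wsm}.

If $p>p_c$, let $G$ be the event that both of the following hold.
\begin{enumerate}[(G1)]
\item Some open path joins $\Lambda(0,k)$ to $\partial\Lambda(0,(K+1)k)$.
\item All open paths in $\Lambda(0,Kk)$ from $\Lambda(0,2k)$ to $\partial\Lambda(0,Kk)$ are connected to each other within $\Lambda(0,Kk)$.
\end{enumerate}
The probability of (G1) tends to $1$, because there is almost surely an infinite cluster. For (G2) we use a standard surgery (cf.\ \cite{Cerf}). If (G2) fails, then two vertices $y,y'\in\Lambda(0,2k)$ are joined to $\partial\Lambda(0,Kk)$ but are not joined to each other in $\Lambda(0,Kk)$. Open the edges of a fixed shortest path from $y$ to $y'$ one by one, and stop just before the edge $f$ that would connect them. The resulting configuration lies in $J_f^{(K-3)k}$, and at most $4dk$ edges were opened. By Lemma~\ref{lem:static}(c), (G2) fails with probability at most
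\[
(4k+1)^{2d}\cdot4dk\cdot a^{-4dk}\cdot C\ee^{-\gamma(K-3)k}\,.
\]
This tends to $0$ once $K$ is a large enough constant.

In either case, call $v\in\Z^d$ \emph{good} if all edges of $\Lambda(kv,(K+1)k)$ are $k$-settled at time $u$, and their forced values satisfy the translate of $G$ by $kv$. Otherwise call $v$ \emph{bad}. A stationary chain takes the same forced values. So by Lemmas~\ref{lem:settle} and~\ref{lem:static}(b), the probability of being good tends to $1$ as $k\to\infty$. Goodness is determined by the updates within distance $(K+2)k$ of $kv$, so the range of dependence in $v$ does not grow with $k$. By the Peierls bound we can fix $k$ so that, for every $m\geq1$, a given site starts a $*$-path of $m$ distinct bad sites with probability at most $\ee^{-m}$. (Two sites are $*$-adjacent if their $\ell^\infty$ distance is $1$.) Set $u_0=k$.

We may assume that $e$ is based at the origin and that $R\geq4(K+3)k$. Consider the sites with $\|v\|_\infty\leq K+2$ together with the bad sites with $\|v\|_\infty\leq R/(2k)+1$, and let $\cC$ be the $*$-component of the origin in this set. With probability at least $1-C\ee^{-cR}$, all sites of $\cC$ satisfy $\|v\|_\infty\leq R/(2k)$. We show that in this case $X_u\notin J_e^R$.

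Let $\partial\cC$ be the set of sites outside $\cC$ that are $*$-adjacent to $\cC$ and are joined to infinity by a nearest-neighbor path avoiding $\cC$. This set is connected \cite[Lemma~2.23]{Kesten} (see also \cite{Timar}), and it consists of good sites. Take an open path from an endpoint of $e$ to the boundary of $B(e,R)$, and follow its image under $y\mapsto\lfloor y/k\rfloor$. After its last visit to $\cC$, the image is at some $v\in\partial\cC$. So the path crosses from $\Lambda(kv,k)$ to $\partial\Lambda(kv,Kk)$.

For $p<p_c$ this is impossible. For $p>p_c$, let $\Gamma_v$ be the path given by (G1) at $v$. By (G2), our path is connected to $\Gamma_v$, and $\Gamma_v$ is connected to $\Gamma_{v'}$ whenever $v,v'\in\partial\cC$ are adjacent. These connections lie in $B(e,R)$ and avoid $e$. Hence if both endpoints of $e$ reach the boundary, they are joined in $B(e,R)\setminus\{e\}$.
\end{proof}

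We can now replace the dynamics by a strictly local map.

\begin{definition}[\emph{Barrier dynamics}]\label{def:barrier}
Let $\ell$ be a large integer, let $\varrho=\ell^{d+3}$, and consider a torus of side-length at least $8\varrho$. Given a configuration $z$, an update sequence $W$ and an edge $e$, let $Z^e$ be the following chain on $B(e,\varrho)$. It starts from $z$, it updates each edge $f$ with the threshold $\kappa_f^{B(f,\ell),1}$, and it regards all edges outside $B(e,\varrho)$ as open. For $t\leq\ell$ set
\[
\Phi_t(z,W)(e)=Z_t^e(e)\,.
\]
A \emph{trail from $e$} is a sequence of updates in $[0,\ell]$ with decreasing times, the first one at $e$, and consecutive ones at distance at most $\ell$. We say that \emph{$e$ fails} if there is a trail from $e$ of length $\ell^{d+2}$, or if some update $(f,t)$ on a trail from $e$ has $Z^e_{t-}\in J_f^\ell$. Let $\zeta_e(z)$ be the probability that $e$ fails.
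\end{definition}

Both $\Phi_t(z,W)(e)$ and the failure of $e$ depend only on the restrictions of $z$ and $W$ to $B(e,\varrho)$. In particular, they do not depend on the surrounding torus.

\begin{lemma}\label{lem:barrier}
\begin{enumerate}[(a)]
\item Let $X$ be the Glauber dynamics started from $z$ and driven by $W$. If $e$ does not fail, then $X_t(e)=\Phi_t(z,W)(e)$ for all $t\leq\ell$, and $X$ and $Z^e$ use the same thresholds at the updates of $e$.
\item There is $c_0>0$ such that $\E_x[\zeta_e(X_u)]\leq\ee^{-2c_0\ell}$ for all $x$ and all $u\geq u_0$. In particular $\pi[\zeta_e]\leq\ee^{-2c_0\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there is no trail from $e$ of length $k=\ell^{d+2}$. Go through the updates $(f,t)$ that lie on trails from $e$, in chronological order. For each of them $B(f,\ell)\subset B(e,\varrho)$, and every earlier update in $B(f,\ell)$ also lies on a trail from $e$. If those earlier updates had the same outcomes in $X$ and $Z^e$, then $X_{t-}=Z^e_{t-}$ on $B(f,\ell)$. In that case either both are in $J_f^\ell$, or both use the same threshold by \eqref{eq:sandwich}. Induction proves (a).

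The same induction shows that if $e$ fails and there is no such long trail, then $X$ itself has an update $(f,t)$ in $B(e,\varrho)\times[0,\ell]$ with $X_{t-}\in J_f^\ell$. After time $u_0$, the expected number of such updates is at most $|B(e,\varrho)|\,\ell\,C\ee^{-c\ell}$ by Lemma~\ref{lem:burn}. The expected number of trails of length $k$ is at most $(|B(e,\ell)|\,\ell)^k/k!\leq\ee^{-k}$. This proves (b).
\end{proof}

Unless stated otherwise, we take $\ell=\lceil\log^2n\rceil$ from now on. Note that $r\geq100\varrho\ell$. Call a configuration $z$ on $\T_n$ or $\T_r$ \emph{tame} if $\zeta_e(z)\leq\ee^{-c_0\ell}$ for all $e$. By Lemma~\ref{lem:barrier}(b) and Markov's inequality, on either torus,
\begin{equation}\label{eq:tame}
\max_x\P_x(X_{u_0}\text{ is not tame})\quad\text{is negligible.}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:reduction}, Part 1: the sparse support}\label{sec:upper}
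By Lemma~\ref{lem:settle} we can choose an integer $s=O(\log\log n)$ with $|B(e,6\varrho)|\,\psi(s)\leq\frac12$.

\begin{definition}[\emph{Update support}]
For an update sequence $W$ on $[0,s]$, consider the edges that are not $s$-settled at time $s$. Link two of them if their distance is at most $5\varrho$, and call the resulting classes \emph{groups}. The \emph{piece} of a group is the union of the boxes $B(e,\varrho)$ over its edges. The \emph{support} $\Delta_W$ is the union of all the pieces. A piece is \emph{small} if its group has diameter at most $7\varrho\ell$, and $W$ is \emph{sparse} if all its pieces are small.
\end{definition}

Distinct pieces are at distance greater than $3\varrho$ from each other.

\begin{lemma}\label{lem:sparse}
The configuration $\Phi_s(z,W)$ depends on $z$ only through $z(\Delta_W)$. The probability that $W$ is not sparse is negligible.
\end{lemma}

\begin{proof}
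For $f\in B(e,s)$ we have $B(e,s)\subset B(f,\ell)$. So by \eqref{eq:sandwich}, the thresholds of $Z^e$ on $B(e,s)$ lie between the free and the wired ones. If $e$ is $s$-settled, then $\Phi_s(z,W)(e)$ does not depend on $z$. Otherwise it depends only on $z$ in $B(e,\varrho)\subset\Delta_W$.

A group of diameter greater than $7\varrho\ell$ contains a path with steps of length at most $5\varrho$ whose ends are more than $7\varrho\ell$ apart. Let $e_1$ be its first edge, and let $e_{i+1}$ be the edge following its last visit to $B(e_i,\varrho)$. This produces $\ell$ unsettled edges at mutual distances greater than $\varrho\geq2s$, with consecutive distances at most $6\varrho$. By independence, such edges exist with probability at most $dn^d(|B(e,6\varrho)|\psi(s))^\ell\leq dn^d2^{-\ell}$.
\end{proof}

\begin{proposition}\label{prop:product}
Let $z$ be tame, let $t$ be of order $\log n$, and put $\delta=3r^{C_1}\ee^{-\lambda(r)(t-s)}$. For each set $A$ that can occur as a small piece there is a function $h_A$ of $\omega(A)$ with
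\[
\pi[h_A]=1\,,\qquad\|h_A-1\|_\infty\leq\delta\,,
\]
and these functions have the following property. For every fixed sparse $W$, the marginal of $P_{t-s}(z,\cdot)$ on $\Delta_W$ is at negligible distance from $\bigotimes_Ah_A\pi_A$, the product being over the pieces of $W$.
\end{proposition}

\begin{proof}
Let $W'$ be the update sequence driving the chain from $z$. By Lemma~\ref{lem:barrier}(a), $X_{t-s}=\Phi_{t-s}(z,W')$ except with negligible probability. The $\varrho$-neighborhoods of the pieces are disjoint, so the restrictions of $\Phi_{t-s}(z,W')$ to the pieces are independent. Let $\nu_A$ be the law of the restriction to $A$.

The $\varrho$-neighborhood of a small piece $A$ lies in a box of radius $9\varrho\ell$. Copy this box, along with the values of $z$ on it, into $\T_r$. Complete the configuration arbitrarily and run the Glauber dynamics on $\T_r$ for time $t-s$. For $e\in A$ the failure probability is still $\zeta_e(z)$. Hence, by Lemma~\ref{lem:barrier}(a) on $\T_r$, the resulting marginal on $A$ is at negligible distance from $\nu_A$.

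By Theorem~\ref{thm:uniform} on $\T_r$, this marginal has a density $h$ with respect to the marginal of $\pi_r$, and $\|h-1\|_\infty\leq\delta/3=o(1)$. By Lemma~\ref{lem:static}(b), the marginals of $\pi_r$ and $\pi_n$ on $A$ are at negligible distance. Therefore $h_A=h/\pi_n[h]$ satisfies $\|h_A-1\|_\infty\leq\delta$, and $h_A\pi_A$ is at negligible distance from $\nu_A$. We conclude by summing the errors over at most $dn^d$ pieces.
\end{proof}

For any $k$ small pieces, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:chi}
\Big\|\bigotimes h_A\pi_A-\bigotimes\pi_A\Big\|_\tv\leq\frac12\Big(\prod\pi[h_A^2]-1\Big)^{1/2}\leq\frac12\big(\ee^{k\delta^2}-1\big)^{1/2}\,.
\end{equation}
Let $X$ start from a tame $z$, and let $W$ consist of its updates in $[t-s,t]$, shifted to $[0,s]$. By Lemma~\ref{lem:barrier},
\begin{equation}\label{eq:last}
X_t=\Phi_s(X_{t-s},W)\quad\text{except with negligible probability,}
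\end{equation}
and the same holds for a stationary chain. Condition on $W$, which is independent of $X_{t-s}$. By Lemma~\ref{lem:sparse}, up to a negligible error, $\|P_t(z,\cdot)-\pi\|_\tv$ is at most the largest distance, over sparse $W$, between the marginals of $P_{t-s}(z,\cdot)$ and $\pi$ on $\Delta_W$. Proposition~\ref{prop:product}, Lemma~\ref{lem:tilt} with $h_i\equiv1$, and \eqref{eq:chi} now yield
\[
\|P_t(z,\cdot)-\pi\|_\tv\leq\tfrac12\big(\exp(dn^d\delta^2)-1\big)^{1/2}+o(1)\,.
\]
For an arbitrary initial state, use \eqref{eq:tame} and apply this bound with $t-u_0$ in place of $t$. Since $\ee^{\lambda(r)(s+u_0)}\leq r^C$, Part~1 follows.\qed

\subsection{Proof of Theorem~\ref{thm:reduction}, Part 2: planting slow configurations}\label{sec:lower}
Put $\eta=\ee^{-\lambda(r)(t+u_0)}/(2dr^d)$, which is at least a fixed negative power of $n$. Apply \eqref{eq:slow-edge} on $\T_r$ at time $t+u_0$, and condition on the states of the two chains at time $u_0$. By \eqref{eq:tame} and Lemma~\ref{lem:barrier}(a), there are an edge $e$ and tame configurations $z,z'$ on $\T_r$ such that
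\begin{equation}\label{eq:bias}
\E\,\Phi_t(z,W)(e)-\E\,\Phi_t(z',W)(e)\geq\eta\,.
\end{equation}
Choose $m=\lfloor n/r\rfloor^d$ edges $e_1,\ldots,e_m$ of $\T_n$, parallel to $e$ and at mutual distances at least $r$. Let $\bar z$ be a configuration on $\T_n$ that carries a copy of $z(B(e,\varrho))$ on each $B(e_i,\varrho)$. Define $\bar z'$ from $z'$ in the same way.

Start the dynamics from $\bar z$ or $\bar z'$. By Lemma~\ref{lem:barrier}(a), except with negligible probability the variables $X_t(e_i)$ coincide with i.i.d.\ Bernoulli variables, whose mean is the corresponding term of \eqref{eq:bias}. Under $\pi$, by Lemma~\ref{lem:tilt}, the law of $(\omega(e_i))_i$ is also at negligible distance from an i.i.d.\ law. For one of the two initial states, the mean differs from the equilibrium mean by at least $\eta/2$. The hypothesis of Part~2 says that $m\eta^2\to\infty$. Chebyshev's inequality for $\sum_i\omega(e_i)$, applied to the i.i.d.\ laws, then gives $\dd_n(t)\to1$.\qed

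\section{Cutoff for the random-cluster model}

We first compare the spectral gaps of different tori. Together with Theorem~\ref{thm:reduction}, this gives cutoff and its location. We then show that the window is bounded, and end with the coupling time.

\subsection{Convergence of the spectral gaps}

\begin{lemma}\label{lem:compare}
For large $N$ and all $\sqrt N\leq N'\leq\infty$ we have $\lambda(N')\leq\lambda(N)+N^{-\alpha}$.
\end{lemma}

\begin{proof}
We construct a local test function. Work on $\T_N$, and use Definition~\ref{def:barrier} with $\ell=\lfloor N^{1/(4(d+3))}\rfloor$, so that $\varrho\leq N^{1/4}$. Let $t=\sqrt\ell$, and let $t_1=O(\log N)$ be as in \eqref{eq:smoothing}. Let $e$ satisfy \eqref{eq:slow-edge} at time $t+t_1$. Put
\[
F_u(z)=\P_z(X_u(e)=1)\,,\qquad v(u)=\var(F_u)\,.
\]
By \eqref{eq:smoothing}, $F_{t+t_1}(\mathbf 1)-F_{t+t_1}(\mathbf 0)\leq C\sqrt{v(t)}$. Therefore
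\begin{equation}\label{eq:var-lower}
v(t)\geq N^{-C}\ee^{-2\lambda(N)t}\geq N^{-C}\ee^{-2\sqrt\ell}\,.
\end{equation}
By the spectral theorem $\log v$ is convex, and $v(0)\leq1$. It follows that
\[
\frac{\cE(F_t)}{\var(F_t)}=-\frac{v'(t)}{2v(t)}\leq\frac1{2t}\log\frac{v(0)}{v(t)}\leq\lambda(N)+\frac{C\log N}{\sqrt\ell}\,.
\]

Now let $G(z)=\E\,\Phi_t(z,W)(e)$. This function takes values in $[0,1]$ and depends only on $B(e,\varrho)$. By Lemma~\ref{lem:barrier}, $\|F_t-G\|_2^2\leq\pi[\zeta_e]\leq\ee^{-2c_0\ell}$. Moreover $\cE(F_t-G)\leq dN^d\|F_t-G\|_2^2$. So replacing $F_t$ by $G$ changes the variance and the Dirichlet form by at most $\ee^{-c\ell}$.

In $\cE(G)$, replace each $\kappa_f$ by $\kappa_f^{B(f,\varrho),1}$. By Lemma~\ref{lem:static}(c), this costs at most $\ee^{-c\ell}$ under either $\pi_N$ or $\pi_{N'}$. Both quantities now depend only on the marginal on $B(e,2\varrho)$. By Lemma~\ref{lem:static}(b), they change by at most $\ee^{-c\ell}$ when $\pi_N$ is replaced by $\pi_{N'}$. Comparing these errors with \eqref{eq:var-lower}, we get $\lambda(N')\leq\lambda(N)+C\ell^{-1/2}\log N$, which proves the lemma.
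\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The case $N'=\infty$ gives $\lambda_\infty\leq\lambda(n)+n^{-\alpha}$. For the other direction, Lemma~\ref{lem:static}(b),(c) shows that the Rayleigh quotient of a fixed local function on $\T_N$ converges to its value under $\pi_\infty$. Hence $\limsup_N\lambda(N)\leq\lambda_\infty$. Applying Lemma~\ref{lem:compare} with $N=n^2,n^4,n^8,\ldots$ and $N'=\sqrt N$ gives
\[
\lambda(n)\leq\lambda_\infty+\sum_{j\geq1}n^{-2^j\alpha}\leq\lambda_\infty+n^{-\alpha}\,.\qedhere
\]
\end{proof}

\subsection{Cutoff and its location}
By Theorem~\ref{thm:gap} and Lemma~\ref{lem:settle}, $\lambda_\infty>0$. Set
\[
t^*=\frac d{2\lambda_\infty}\log n\,.
\]
Our choice of $r$ gives $|\lambda(r)-\lambda_\infty|\leq1/\log n$. So for $t=O(\log n)$, the quantities $\ee^{-\lambda(r)t}$ and $\ee^{-\lambda_\infty t}$ differ by a bounded factor. By Theorem~\ref{thm:reduction}, for a large enough constant $C_3$,
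\begin{equation}\label{eq:location}
\dd_n(t^*-C_3\log\log n)\to1\,,\qquad\dd_n(t^*+C_3\log\log n)\to0\,.
\end{equation}
This proves cutoff and the first estimate of Theorem~\ref{thm:Zd}.\qed

\subsection{The window is bounded}
Proposition~\ref{prop:product} describes a projection of the chain at an earlier time. The next statement describes the full law at time $t$.

\begin{proposition}\label{prop:factor}
Let $z$ be tame and let $|t-t^*|\leq C_3\log\log n$. There are sets $Q_j^+\subset E_n$ at mutual distances greater than $\log^2n$, and functions $f_j$ of $\omega(Q_j^+)$ with $\pi[f_j]=1$ and $\|f_j-1\|_\infty\leq\frac12$, such that
\[
\Big\|P_t(z,\cdot)-\Big(\prod_jf_j\Big)\pi\Big\|_\tv=o(1)\,,
\]
uniformly in $z$ and $t$.
\end{proposition}

\begin{proof}
Take $h_A$ and $\delta$ from Proposition~\ref{prop:product}. In the present range of $t$ we have $n^d\delta^2\leq(\log n)^C$.

Divide $\Z/n\Z$ into $\lceil n^{3/4}\rceil$ intervals of nearly equal length, and delete the last $\lceil n^{1/8}\rceil$ points of each. Let $Q_1,Q_2,\ldots$ be the sets of edges based in products of $d$ shortened intervals. These sets are more than $n^{1/8}$ apart, each has at most $dn^{d/4}$ edges, and only $O(n^{d-1/8})$ edges lie outside their union.

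For an update sequence $W$ on $[0,s]$, let $F_j(\omega,W)$ be the product of $h_A(\omega)$ over the small pieces $A$ whose group is contained in $Q_j$. Let $F=\prod_jF_j$. Each $F_j$ depends only on $\omega$ and $W$ within distance $6\varrho$ of $Q_j$. Since $|Q_j|\delta\to0$, we have $\|F_j-1\|_\infty=o(1)$. By Lemma~\ref{lem:tilt}, for every $W$ and up to negligible relative errors,
\begin{equation}\label{eq:moments}
\pi[F_j]=\pi[F]=1\,,\qquad\pi[F_j^2]\leq\ee^{|Q_j|\delta^2}\,,\qquad\pi[F^2]\leq\ee^{dn^d\delta^2}\,.
\end{equation}
Let $\P$ be the joint law of $W$ and of a stationary chain $(Y_u)_{u\leq s}$ driven by it. Define the measure $\Q=F(Y_0,W)\,\P$.

\smallskip
\emph{Step 1: the distribution of $Y_s$ under $\Q$ is within $o(1)$ of $P_t(z,\cdot)$.}
By \eqref{eq:moments}, the distribution of $W$ under $\Q$ is at negligible distance from its law under $\P$. Fix a sparse $W$. By Lemma~\ref{lem:tilt}, the marginal of $F(\cdot,W)\pi$ on $\Delta_W$ is at negligible distance from a product over the pieces. In this product a piece contributes $h_A\pi_A$ if it appears in $F$, and $\pi_A$ otherwise.

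A piece that does not appear in $F$ has a group meeting the complement of $\bigcup Q_j$. There are $O(n^{d-1/8})$ such pieces, and $n^{d-1/8}\delta^2\to0$. So by \eqref{eq:chi}, this product is within $o(1)$ of $\bigotimes_Ah_A\pi_A$. Proposition~\ref{prop:product}, Lemma~\ref{lem:sparse} and \eqref{eq:last} now show that the distribution of $\Phi_s(Y_0,W)$ under $\Q$ is within $o(1)$ of $P_t(z,\cdot)$.

To replace $\Phi_s(Y_0,W)$ by $Y_s$, we check that failures remain rare under $\Q$. Extend $W$ to $[0,\ell]$, and fix $W$ and $e$. The failure of $e$ is then an event $H$ depending only on $Y_0$ in $B(e,\varrho)$. At most one piece is within distance $\varrho/2$ of this box. Let $F'$ be $F$ with the factor of that piece removed. Then $F\leq2F'$, and $\pi[F']\leq2$ by Lemma~\ref{lem:tilt}. By Lemma~\ref{lem:static}(a),
\[
\pi[F\,;H]\leq4\big(\pi(H)+2|B(e,\varrho)|\,w(\lfloor\varrho/2\rfloor)\big)\,.
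\]
Average over $W$, apply Lemma~\ref{lem:barrier}(b), and sum over $e$. We find that the $\Q$-measure of the event that some edge fails is negligible, as required.

\smallskip
\emph{Step 2: time reversal.}
By Step 1 it suffices to approximate the density $\E[F(Y_0,W)\mid Y_s]$ in $L^1(\pi)$.

Given the times and places of the updates, $Y$ is a sequence of $\pi$-reversible steps started from $\pi$. Hence the reversed process is again a stationary Glauber dynamics, with updates at the reflected times. We realize it from $Y_s$ and an independent update sequence $W^{\mathrm{rev}}$.

The forward marks can be recovered as follows. Each update has the same threshold $\kappa$ in both directions of time, because $\kappa_e$ does not depend on $\omega(e)$. Given the trajectory and the times and places of the updates, the forward marks are independent. Each is uniform on $[0,\kappa]$ if the forward update left its edge open, and uniform on $(\kappa,1]$ otherwise. We attach one more independent uniform variable to each point of $W^{\mathrm{rev}}$, and use it to generate this mark.

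In this construction, $Y_0(e)$ and the updates of $W$ at $e$ are determined by $W^{\mathrm{rev}}$ at $e$, the reversed trajectory of $e$, and the thresholds at its updates. Replace the last two by their counterparts in the barrier dynamics started from $Y_s$ and driven by $W^{\mathrm{rev}}$, now with the much larger parameter $\ell'=\lfloor n^{\alpha}\rfloor$. Its range is $(\ell')^{d+3}\leq n^{1/10}$. Call the result $(\tilde Y_0,\tilde W)$. By Lemma~\ref{lem:barrier},
\begin{equation}\label{eq:reverse-error}
\P\big((\tilde Y_0,\tilde W)\neq(Y_0,W)\big)\leq dn^d\ee^{-2c_0\ell'}\,.
\end{equation}

Let $\tilde F_j=F_j(\tilde Y_0,\tilde W)$ and $\tilde F=\prod_j\tilde F_j$. Let $Q_j^+$ be the $2n^{1/10}$-neighborhood of $Q_j$; these sets are more than $\log^2n$ apart. Each $\tilde F_j$ is a function of $Y_s$ and $W^{\mathrm{rev}}$ on $Q_j^+$. Hence the $\tilde F_j$ are independent given $Y_s$, and
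\[
\E[\tilde F\mid Y_s]=\prod_j\tilde f_j(Y_s)\,,\qquad\text{where }\tilde f_j=\E[\tilde F_j\mid Y_s]\text{ depends only on }Y_s(Q_j^+)\,.
\]
Apply Lemma~\ref{lem:tilt} to the functions $\E[\tilde F_j^2\mid Y_s]$, and then use \eqref{eq:reverse-error} and \eqref{eq:moments}. This gives
\[
\E\tilde F^2=(1+o(1))\prod_j\E\tilde F_j^2\leq2\ee^{dn^d\delta^2}\,.
\]
So both $F(Y_0,W)$ and $\tilde F$ have $L^2$ norm at most $\exp((\log n)^C)$. Since $\ell'$ is a power of $n$, Cauchy--Schwarz and \eqref{eq:reverse-error} show that $\E|F(Y_0,W)-\tilde F|\to0$.

Finally, $\|\tilde f_j-1\|_\infty=o(1)$, and $\pi[\tilde f_j]-1$ is negligible by \eqref{eq:moments} and \eqref{eq:reverse-error}. The functions $f_j=\tilde f_j/\pi[\tilde f_j]$ therefore have all the stated properties.
\end{proof}

\begin{proof}[Proof of the second estimate of Theorem~\ref{thm:Zd}]
Let $t=\tmix(1-\epsilon)$. By \eqref{eq:location}, Proposition~\ref{prop:factor} applies at this time. Fix a tame $z$, and put
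\[
f=\prod_jf_j\,,\qquad\sigma^2=\sum_j\pi\big[(f_j-1)^2\big]\,.
\]
For $|x|\leq\frac12$ we have $\sqrt{1+x}\leq1+x/2-x^2/16$. Since $\|P_t(z,\cdot)-\pi\|_\tv\leq1-\epsilon$, Lemma~\ref{lem:tilt} gives
\[
\epsilon-o(1)\leq\pi[\min(f,1)]\leq\pi\big[\sqrt f\,\big]=(1+o(1))\prod_j\pi\big[\sqrt{f_j}\,\big]\leq(1+o(1))\ee^{-\sigma^2/16}\,.
\]
Hence $\ee^{\sigma^2}\leq(2/\epsilon)^{16}$ for large $n$. By Lemma~\ref{lem:tilt} once more, $\pi[f]=1+o(1)$ and $\pi[f^2]\leq(1+o(1))\ee^{\sigma^2}$. It follows that for $v\geq0$,
\[
\|P_{t+v}(z,\cdot)-\pi\|_\tv\leq\tfrac12\big\|P_vf-\pi[f]\big\|_2+o(1)\leq\ee^{-\lambda(n)v}(2/\epsilon)^8+o(1)\,.
\]
Take $v=10\lambda_\infty^{-1}\log(2/\epsilon)$. As $\lambda(n)\geq\frac9{10}\lambda_\infty$, the last bound is at most $\epsilon/2+o(1)$, uniformly over tame $z$. By \eqref{eq:tame}, $\dd_n(u_0+t+v)\leq\epsilon$ for large $n$. That is,
\[
\tmix(\epsilon)-\tmix(1-\epsilon)\leq u_0+10\lambda_\infty^{-1}\log(2/\epsilon)\,.
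\]
This completes the proof of Theorem~\ref{thm:Zd}, and with it those of Theorem~\ref{thm:Z2} and Corollary~\ref{cor:regimes}.
\end{proof}

\subsection{The coupling time}

\begin{proof}[Proof of Theorem~\ref{thm:cftp}]
Let $t$ be of order $\log n$. For a tame $z$ and an edge $e$, copy $z(B(e,\varrho))$ into $\T_r$. Lemma~\ref{lem:barrier}(a) on both tori and Theorem~\ref{thm:uniform} on $\T_r$ give
\[
\big|\P_z(X_t(e)=1)-\pi_r[\omega(e)]\big|\leq r^{C_1}\ee^{-\lambda(r)t}+2\ee^{-c_0\ell}\,.
\]
By \eqref{eq:tame}, monotonicity and a union bound over the edges,
\[
\P(T_n>u_0+t)\leq2dn^dr^{C_1}\ee^{-\lambda(r)t}+o(1)\,.
\]
This tends to $0$ for $t=2t^*+C\log\log n$ with $C$ large.

For the lower bound, take $\bar z,\bar z',e_i,m,\eta$ from Section~\ref{sec:lower}. The events $\{\Phi_t(\bar z,W)(e_i)\neq\Phi_t(\bar z',W)(e_i)\}$ are independent, and by \eqref{eq:bias} each has probability at least $\eta$. If $T_n\leq t$, then by monotonicity the chains started from $\bar z$ and $\bar z'$ agree at time $t$. Lemma~\ref{lem:barrier}(a) therefore gives
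\[
\P(T_n\leq t)\leq(1-\eta)^m+o(1)\,.
\]
This tends to $0$ for $t=2t^*-C\log\log n$ with $C$ large.
\end{proof}

\end{document}
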